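\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\bigbreak}
\newcommand{\vare}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\def\LL{,\ldots,}

\title{Monochromatic induced trees and chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nguyen, Scott and Seymour showed that a graph $G$ with bounded clique number and no induced copy of a fixed forest has a
stable set of size $|G|^{1-o(1)}$. They also proposed a multicolour strengthening of the Gy\'arf\'as-Sumner conjecture:
the chromatic number should be bounded even if the edges are coloured with a bounded number of colours and only the
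monochromatic induced copies of the forest are excluded. They left this open even for the four-vertex path.

We prove it for every forest and every number of colours. In particular, all these graphs have stable sets of linear size.
\end{abstract}

\section{Introduction}

All graphs are simple, and are finite except for one disjoint union used in sections 5 and 6. We write $|G|$, $\chi(G)$,
$\omega(G)$ and $\alpha(G)$ for the order, chromatic number, clique number and stability number of $G$, and $N(v)$ for the set
of neighbours of a vertex $v$. Our starting point is the main theorem of Nguyen, Scott and Seymour~\cite{nss}:

\begin{thm}\label{old}
Fix a forest $H$ and an integer $k\ge1$. If $\omega(G)\le k$ and $G$ has no induced copy of $H$, then
$\alpha(G)\ge |G|^{1-o(1)}$ and $\chi(G)\le |G|^{o(1)}$.
\end{thm}

This was a step towards the conjecture of Gy\'arf\'as~\cite{gyarfas} and Sumner~\cite{sumner} that these graphs have bounded
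chromatic number. Bierbaumer and Buci\'c~\cite{bb} improved the bound to $\chi(G)=O((\log|G|)^{14k})$. Very recently,
Hodor, Illingworth, Micek and Steiner~\cite{hims} proved the conjecture itself. (We know of their proof through~\cite{chenlin}.
We do not use it, and have not compared its method with ours.)

We show that the chromatic number remains bounded under a much weaker hypothesis. In a {\em $q$-coloured graph}, each edge has
a colour from $\{1\LL q\}$, with no restriction on edges that meet. An induced subgraph is {\em monochromatic} if its edges all
have one colour. We stress that it must be induced in the whole graph, not just in a colour class. Our main result is:

\begin{thm}\label{main}
For every forest $H$ and all integers $k,q\ge1$, there exists $c$ with the following property. If $G$ is a $q$-coloured graph
with $\omega(G)\le k$ and with no monochromatic induced copy of $H$, then $\chi(G)\le c$, and hence $\alpha(G)\ge |G|/c$.
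\end{thm}

This is conjecture 4.1 of~\cite{nss}. Its authors doubted it, and reported that for the four-vertex path they could prove it only
when $q\le3$. For general $H$ and $q$ they obtained the bound $\alpha(G)\ge|G|^{1-o(1)}$.

The case $q=1$ is the result of~\cite{hims}, and the two natural ways to reduce \ref{main} to that case both fail. It does not help to
find a huge induced tree, since every tree has a 2-colouring of its edges with no monochromatic four-vertex path. Nor does it help to
pick a colour class with large chromatic number, since that colour may contain no induced four-vertex path (see section 7).

It follows from \ref{main} that, when finitely many coloured graphs are excluded, nearly linear stable sets already force bounded
chromatic number:

\begin{thm}\label{char}
Let $\mathcal H$ be a finite set of $q$-coloured graphs, and let $\mathcal G_k$ be the class of $q$-coloured graphs with clique
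number at most $k$ and no induced subgraph in $\mathcal H$. The following are equivalent:
\begin{itemize}
\item for every $k$, the graphs in $\mathcal G_k$ have bounded chromatic number;
\item for every $k$, the graphs $G\in\mathcal G_k$ satisfy $\alpha(G)\ge|G|^{1-o(1)}$;
\item for each colour, $\mathcal H$ contains a forest whose edges all have that colour.
\end{itemize}
\end{thm}

The first statement clearly implies the second. The second implies the third, as observed in~\cite{nss}, because of the graphs
with large girth and small stable sets found by Erd\H{o}s~\cite{erdos}. To get the first from the third, apply \ref{main} to
the disjoint union of the forests.

Here is an outline of the proof of \ref{main}. We give the vertices lists of bounded size, and try to grow trees whose vertices
have disjoint lists. Section 2 reduces this to finding suitable orderings of the vertices. These are easy to find if we may discard a
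constant fraction of the graph, and that gives linear stable sets (section 3). In section 4 we use those stable sets to find
orderings without such a loss. Consequently the growth can only stop when the ends of every remaining edge have intersecting
lists (section 5). In that case the graph behaves like a shift graph, and in section 6 we find the tree by a different method.

\section{Growing a tree}

Until the end of section 6, fix integers $q,\kappa\ge1$, and a tree $T$ with $t\ge2$ vertices, no two of which have the same
neighbours. Let $\cC$ be the class of finite $q$-coloured graphs that have no monochromatic induced copy of $T$, and in which every
set $N(v)$ can be partitioned into $\kappa$ stable sets. All constants may depend on $T,q,\kappa$. We will prove:

\begin{thm}\label{local}
The graphs in $\cC$ have bounded chromatic number.
\end{thm}

This implies \ref{main} by induction on $k$, the case $k=1$ being trivial. Indeed, the inductive hypothesis provides $\kappa$; and
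we obtain $T$ by taking a tree with $H$ as an induced subgraph and attaching a new leaf to each vertex.

The condition on $T$ has a convenient consequence. If $\psi:V(T)\to V(G)$ sends adjacent pairs to adjacent pairs, and nonadjacent
pairs to nonadjacent or equal pairs, then $\psi$ is injective, and so gives an induced copy of $T$.

A {\em weighting} of a finite set is a nonnegative real function $y$ on it. We write $y(X)$ for the weight of a subset $X$,
and $|y|$ for the total weight. A family of sets {\em shatters} $X$ if every subset of $X$ is the intersection of $X$ with a member of the
family. We use the $\vare$-net theorem of Haussler and Welzl~\cite{hw}: if a family of subsets of a finite set shatters no set of
size $d$, then for every nonzero weighting $y$, some set of size bounded in terms of $d$ and $\vare$ meets every member of weight
at least $\vare|y|$.

\begin{thm}\label{net}
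For all $\vare>0$ there exists $s$ such that, for every $G\in\cC$ and every nonzero weighting $y$ of $V(G)$, some set of at most
$s$ vertices meets every set $N(v)$ with $y(N(v))\ge\vare|y|$.
\end{thm}
\Proof
By~\cite{erdos} there is a bipartite graph $B$, with sides $B_1,B_2$, that has girth more than $t$ and minimum degree at least
$2tq\kappa^2$. It suffices to show that the sets $N(v)$ shatter no set of size $|B_1|+1$. Suppose they do, and identify that set
with $B_1\cup\{z\}$. Let $\psi$ be the identity on $B_1$, and for $b\in B_2$ let $\psi(b)$ be a vertex whose set of neighbours in
$B_1\cup\{z\}$ is $N_B(b)\cup\{z\}$.

Each of $\psi(B_1),\psi(B_2)$ has a common neighbour, and so can be partitioned into $\kappa$ stable sets. Classify each edge of $B$
by the colour of its image and the stable sets containing the images of its ends. Some class has average degree at least $2t$,
and so contains $T$ as a subgraph. This copy is induced in $B$ because of the girth, so its image is a monochromatic induced copy
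of $T$, a contradiction. This proves \ref{net}.~\bbox

A {\em list assignment} $L$ gives each vertex $v$ a finite set $L(v)$, and has {\em size at most $\ell$} if every list does. For a
set of vertices or a subgraph $X$, we write $L(X)$ for the union of its lists. A subgraph is {\em $L$-rainbow} if the lists of its
vertices are pairwise disjoint. Whenever list assignments called $L$ and $Z$ have been specified, we define
$$F(v)=\{x\in N(v):Z(x)\cap L(v)=\emptyset\}.$$

Let $r=(t+1)^t$ and $n_0=q(t+2)^t$. A {\em shoot} is a rooted induced subtree with at most $r$ vertices. If $h$ is an
integer-valued function on the vertices, a shoot is {\em $h$-topped} if its root has the largest value of $h$ among its vertices
(ties are allowed). Given functions $h_1\LL h_i$, two shoots are {\em alike} if they are isomorphic as coloured rooted trees, and are
$h_j$-topped for the same values of $j$. A {\em $c$-extension} of a shoot $\tau$, with respect to $h_1\LL h_i$, is an induced tree
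made of $t$ disjoint shoots alike to $\tau$ and one more vertex, joined to their roots by edges of colour $c$.

The next lemma says that there are only boundedly many obstructions to extending at a given vertex.

\begin{thm}\label{extend}
For all $\ell$ there exists $\ell'$ with the following property. Let $G\in\cC$, let $L$ be a list assignment of size at most $\ell$
with nonempty lists, and let $h_1\LL h_i$ be given, where $0\le i\le n_0$. Then there are list assignments $Y,Z$ of size at
most $\ell'$, with $x\in Y(x)\subseteq V(G)$ and $Z(x)\subseteq L(G)$ for all $x$, such that the following holds. Let $\tau$ be an
$L$-rainbow shoot with root $v$, let $x\in F(v)$, and suppose that
$$Y(x)\cap F(u)=\emptyset\quad\text{and}\quad Z(Y(x))\cap L(u)=\emptyset$$
for every vertex $u\ne v$ of $\tau$. Then $\tau$ has an $L$-rainbow $c$-extension, where $c$ is the colour of $xv$.
\end{thm}
\Proof
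Fix $x$, and partition $N(x)$ into $\kappa$ stable sets. Consider the $L$-rainbow shoots $\tau$ with $L(\tau)\cap L(x)=\emptyset$ in
which the root, and no other vertex, is adjacent to $x$. Put two of them in the same class if they are alike, their roots lie in the
same stable set, and their roots are joined to $x$ by edges of the same colour. The number of classes is bounded.

Let $\delta=1/(t^2r(\ell+1))$. Call a class {\em spread} if it has a probability distribution under which each of the following
events has probability at most $\delta$:
\begin{itemize}
\item for each $z\in V(G)$, the event that $z$ is adjacent to a non-root vertex of $\tau$;
\item for each $a\in L(G)$, the event that $a\in L(\tau)$.
\end{itemize}
Draw $t$ shoots independently from such a distribution. For each ordered pair of them, the probability that their lists meet, or
that a non-root vertex of the second has a neighbour in the first, is at most $r(\ell+1)\delta=t^{-2}$. Hence with positive
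probability this happens for no pair. The shoots are then disjoint, and their roots are pairwise nonadjacent, so with $x$ they
form the extension required for every member of the class.

Now take a class that is not spread. By the minimax theorem, there are weightings $y$ of $V(G)$ and $y'$ of $L(G)$, with
$|y|+|y'|=1$, such that every $\tau$ in the class satisfies
$$y'(L(\tau))+\sum_u y(N(u))>\delta,$$
where the sum is over the non-root vertices of $\tau$. Thus either $y(N(u))\ge\delta/(2r)$ for some non-root $u$, or
$y'(a)\ge\delta/(2r\ell)$ for some $a\in L(\tau)$. If $y\ne0$, put into $Y(x)$ the set given by \ref{net} with $\vare=\delta/(2r)$.
Put into $Z(x)$ all $a$ with $y'(a)\ge\delta/(2r\ell)$. Do this for every class that is not spread, and finally add $x$ to $Y(x)$
and $L(x)$ to $Z(x)$. Both sets have bounded size.

Let $\tau$ be as in the statement. Then $L(\tau)\cap Z(x)=\emptyset$. Moreover, no non-root vertex $u$ has a neighbour in $Y(x)$,
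since by the second displayed condition such a neighbour would belong to $F(u)$, contrary to the first. Hence $\tau$ lies in one
of the classes, and that class is spread. This proves \ref{extend}.~\bbox

Let $G$ be a disjoint union of members of $\cC$. A {\em tower of height $n$} in $G$ consists of:
\begin{itemize}
\item non-null subgraphs $G_0\supseteq\cdots\supseteq G_n$, all of whose components are induced subgraphs of $G$;
\item list assignments $L_i$ on $G_i$ for $0\le i\le n$, with nonempty lists, such that $L_{i-1}(v)\subseteq L_i(v)$ for $i\ge1$ and
$v\in V(G_i)$; and
\item for $1\le i\le n$, a function $h_i:V(G_i)\to\mathbb Z$ and a colour $c_i$, such that every $L_i$-rainbow $h_i$-topped shoot
of $G_i$ has an $L_{i-1}$-rainbow $c_i$-extension in $G_{i-1}$, with respect to $h_1\LL h_{i-1}$.
\end{itemize}
The functions $h_i$ need not be related to each other. This does not matter, because we can move the root as the tree grows.

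\begin{thm}\label{tower}
There is no tower of height $n_0$.
\end{thm}
\Proof
Suppose there is, and choose a colour $c$ and a set $J_0$ of $(t+2)^t$ indices $i$ with $c_i=c$. For $0\le s<t$ we construct a shoot
$\tau_s$ and a set $J_s\subseteq J_0$ with $|J_s|\ge(t+2)^{t-s}$, such that:
\begin{itemize}
\item $\tau_s$ has at most $(t+1)^s$ vertices, and all its edges have colour $c$;
\item for each $j\in J_s$, $\tau_s$ is an $L_j$-rainbow $h_j$-topped shoot of $G_j$; and
\item every rooted tree with at most $s$ edges embeds in $\tau_s$, root to root.
\end{itemize}
Let $\tau_0$ be a vertex of $G_{n_0}$. Given $\tau_s$ with $s<t-1$, let $i=\max J_s$. Take an $L_{i-1}$-rainbow $c$-extension of
$\tau_s$ in $G_{i-1}$, formed by a vertex $x$ and shoots with roots $v_1\LL v_t$. For each $j\in J_s\setminus\{i\}$, the maximum of
$h_j$ on the extension is attained at one of $x,v_1\LL v_t$. So one of these vertices attains the maximum for all $j$ in a set
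$J_{s+1}\subseteq J_s\setminus\{i\}$ of size at least $(|J_s|-1)/(t+1)\ge(t+2)^{t-s-1}$. Let $\tau_{s+1}$ be the extension, rooted
at that vertex. The first two conditions hold.

For the third, let $R$ be a rooted tree with at least one and at most $s+1$ edges. If the new root is $x$, embed the subtrees of $R$
at the children of its root into different shoots. If the new root is $v_1$, say, choose a child $b$ of the root of $R$ and map it to $x$.
Embed the subtrees at the children of $b$ into different shoots among those rooted at $v_2\LL v_t$, and embed the rest of $R$ into
the shoot rooted at $v_1$.

Thus $\tau_{t-1}$ contains a monochromatic induced copy of $T$, a contradiction. This proves \ref{tower}.~\bbox

\section{Linear-sized stable sets}

Next we build a tower while keeping a constant fraction of the weight at each step. We need an easy lemma.

\begin{thm}\label{thin}
Let $L,M$ be list assignments of size at most $\ell$ on a finite set, and let $w$ be a weighting of that set. Then there is a subset $X$
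with $w(X)\ge4^{-\ell}|w|$ such that $M(v)\cap L(u)\subseteq L(v)$ for all $u,v\in X$.
\end{thm}
\Proof
Mark each element of the lists independently with probability $1/2$. Put $v$ in $X$ if every element of $L(v)$ is marked and no
element of $M(v)\setminus L(v)$ is marked. The inclusion always holds, and $w(X)$ has expectation at least $4^{-\ell}|w|$.
This proves \ref{thin}.~\bbox

In the next proof we repeatedly remove a set together with a set of obstructions of comparable weight, an idea taken from~\cite{nss}.

\begin{thm}\label{linear}
There exists $\gamma_0>0$ such that for every $G\in\cC$ and every weighting $w$ of $V(G)$, some stable set has weight at least
$\gamma_0|w|$.
\end{thm}
\Proof
We may assume that $G$ is non-null and all weights are positive. Call a set {\em heavy} if its weight is at least a positive constant times
$|w|$. The constant decreases during the proof, but only a bounded number of times. By \ref{tower}, it suffices to find either a heavy
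stable set or a tower of height $n_0$. We build the tower so that each $G_i$ is an induced subgraph with heavy vertex set, $L_i$ has
size at most $i+1$, and adjacent vertices of $G_i$ have disjoint lists. Start with $G_0=G$ and $L_0(v)=\{v\}$.

Given a tower of height $i<n_0$, apply \ref{extend} to $G_i$ with $L=L_i$, obtaining $Y,Z$ of size at most $\ell'$. By \ref{thin} with
$M=Z$, there is a heavy set $X\subseteq V(G_i)$ such that $x\in F(v)$ for all adjacent $x,v\in X$. Let
$A_1=\{v\in X:F(v)\ne\emptyset\}$. Since $X\setminus A_1$ is stable, we may assume that $A_1$ is heavy.

While $A_j\ne\emptyset$, choose $x_j\in V(G_i)$ to maximize the weight of $I_j=\{v\in A_j:x_j\in F(v)\}$, and let
$$A_{j+1}=\{u\in A_j:Y(x_j)\cap F(u)=\emptyset\}.$$
Then $\emptyset\ne I_j\subseteq A_j\setminus A_{j+1}$ and $w(A_j\setminus A_{j+1})\le\ell'w(I_j)$. So the sets $I_j$ are disjoint and
have heavy union. Losing a factor of at most $q\kappa$, we shrink them so that each is stable, and the edges from $x_j$ to $I_j$
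all have one colour $c_{i+1}$, independent of $j$.

For $v\in I_j$, let $h_{i+1}(v)=-j$ and $M(v)=Z(Y(x_j))$, and let $L_{i+1}(v)=L(v)\cup\{a_j\}$, where the $a_j$ are distinct new
symbols. Apply \ref{thin} to $L,M$ on the union of the sets $I_j$, and let $G_{i+1}$ be induced on the resulting heavy set.
Adjacent vertices of $G_{i+1}$ have disjoint lists.

Let $\tau$ be an $L_{i+1}$-rainbow $h_{i+1}$-topped shoot of $G_{i+1}$, with root $v\in I_j$. Every other vertex $u$ of $\tau$ lies in
some $I_{j'}$ with $j'>j$, and so $Y(x_j)\cap F(u)=\emptyset$. Also
$Z(Y(x_j))\cap L(u)\subseteq L(v)\cap L(u)=\emptyset$. By \ref{extend}, with $x=x_j$, we have a tower of height $i+1$.
This proves \ref{linear}.~\bbox

\section{Ordering the vertices}

For chromatic number we cannot discard the obstructions, since they might carry almost all of it. In this section we find an
ordering that deals with every vertex $v$ for which $F(v)\ne\emptyset$.

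The first step is that excluding an induced tree forces many four-cycles, and hence dense pieces. Bierbaumer and Buci\'c~\cite{bb}
use the same principle. We need a weighted, coloured version, which depends on \ref{linear}. If $y$ is a weighting of $V(G)$ and $S$
is a function on $V(G)^2$, we write
$$S_y[X]=\sum_{x,x'\in X}S(x,x')y(x)y(x').$$

\begin{thm}\label{cycles}
For all $\ell$ there exists $K\ge1$ with the following property. Let $G\in\cC$, let $L,Z$ be list assignments of size at most $\ell$, and
let $y$ be a weighting of $V(G)$. Then there are a weighting $y'$ of $V(G)$ and a symmetric function $S:V(G)^2\to[0,1]$ such that:
\begin{itemize}
\item $|y'|\le|y|/16$, and $\sum_{x'}S(x,x')y(x')\le K$ for every vertex $x$; and
\item $y'(F(u))+K S_y[F(u)]\ge3\min(1,\,y(F(u))-1)$ for every vertex $u$.
\end{itemize}
\end{thm}
\Proof
Let $K\ge96$ be sufficiently large. Let $U=\{u:y(F(u))\ge1\}$; we may assume that $U\ne\emptyset$. The pairs $(y',S)$ satisfying the
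first bullet form a compact convex set. By the minimax theorem, it suffices to find, for each nonzero weighting $w$ of $U$, such a pair with
$$\sum_{u\in U}w(u)\bigl(y'(F(u))+KS_y[F(u)]\bigr)\ge3|w|.$$
Scale $w$ so that the maximum over $x$ of $w(\{u:x\in F(u)\})$ is $1$. Then $|w|\le\sum_uw(u)y(F(u))\le|y|$.
If $|w|\le|y|/48$, take $S=0$, and let $y'$ put weight $|y|/16$ on a vertex $x$ attaining the maximum.

So we may assume that $|w|>|y|/48$. Let $U'=\{u\in U:y(F(u))\le96\}$. Then $w(U\setminus U')\le|y|/96$, and so $w(U')\ge|y|/96$.
Take $y'=0$ and
$$S(x,x')=w(\{u\in U':x,x'\in F(u)\}).$$
The first bullet holds. Let
$$\Sigma=\sum_{u\in U'}w(u)S_y[F(u)]=\sum_{x,x'}S(x,x')^2y(x)y(x').$$
It is enough to show that $\Sigma\ge3|y|/K$.

Form a bipartite graph with left side $U'$ and right side a copy of $V(G)$, joining $u$ to $x$ if $x\in F(u)$. Weight the sides by
$w$ and $y$, and give the edge $ux$ weight $w(u)y(x)$. The total edge weight is at least $|y|/96$, and the neighbours of any vertex
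have total weight at most $96$.

We pass to a subgraph as follows. Mark each list element independently with probability $1/2$. Keep a left vertex $u$ if all of $L(u)$
is marked, and a right vertex $x$ if none of $Z(x)$ is marked. For some outcome, a fraction at least $4^{-\ell}$ of the edge weight
survives. Next apply \ref{linear} to each side in turn, weighting a vertex by the total weight of the surviving edges at it, so that each
side becomes stable in $G$. Then keep only the edges of the heaviest colour. The remaining edge weight is at least $3\gamma|y|$, for a
constant $\gamma=\gamma(\ell)>0$. Finally, repeatedly delete vertices whose remaining neighbours have total weight less than $\gamma$. This
loses edge weight at most $\gamma(|w|+|y|)\le2\gamma|y|$. Call the resulting graph $\Gamma$.

Call the two sides of $T$ left and right, and consider the homomorphisms $\psi:T\to\Gamma$ that respect sides. Weight each by the product,
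over the vertices of $T$, of the weights of their images. Mapping one edge and then one vertex at a time shows that their total weight
is at least $\gamma^{t-1}|y|$. None gives an induced copy of $T$ in $G$. Since the sides are stable, each $\psi$ has a nonadjacent pair
$a,b\in V(T)$, with $a$ on the left and $b$ on the right, whose images are adjacent in $G$. By the marking, $\psi(b)\in F(\psi(a))$.

Fix $a,b$, let $a'$ be the neighbour of $a$ on the path to $b$, and let $\vare>0$. Both $\psi(a')$ and $\psi(b)$ lie in $F(\psi(a))$.
The maps with $S(\psi(a'),\psi(b))\le\vare$ have total weight at most $96^t\vare|y|$: if we map $T$ outwards from $b$, the choices for
$\psi(a)$ have total weight at most $\vare$. The other maps have total weight at most $96^t\Sigma/\vare^2$, since the choices for the
pair $(\psi(a'),\psi(b))$ have total weight at most $\Sigma/\vare^2$. Summing over $a,b$ gives
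$$\gamma^{t-1}|y|\le t^296^t\left(\vare|y|+\Sigma/\vare^2\right).$$
With $\vare=\gamma^{t-1}/(2t^296^t)$ this yields $\Sigma\ge\vare^3|y|$, which suffices if $K\ge3/\vare^3$. This proves \ref{cycles}.~\bbox

Now we obtain the ordering.

\begin{thm}\label{order}
For all $\ell\ge1$ and $\vare>0$ there exists $\ell'$ with the following property. Let $G\in\cC$, and let $L,Y,Z$ be list assignments of
size at most $\ell$, with $x\in Y(x)\subseteq V(G)$ for all $x$. Let $A=\{v:F(v)\ne\emptyset\}$. Then each $v\in A$ can be given an integer
$h(v)$, a neighbour $f(v)$, a set $M(v)$ of at most $\ell'$ vertices, and a probability distribution $\mu_v$ on $F(v)$, such that
$$\mu_v(\{x:Y(x)\cap F(u)\ne\emptyset\})\le\vare$$
for all $u,v\in A$ with $h(u)\le h(v)$ and $f(v)\notin M(u)$.
\end{thm}
\Proof
Write $F^+(u)=\{x:Y(x)\cap F(u)\ne\emptyset\}$, so that $F(u)\subseteq F^+(u)$. For a weighting $y$, define
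$y^*(z)=y(\{x:z\in Y(x)\})$. Then $|y^*|\le\ell|y|$ and $y(F^+(u))\le y^*(F(u))$. Let $K$ be as in \ref{cycles}. Let $b_i=4^{1-i}|G|$, and
choose $n\ge1$ with $b_n<2$.
\\
\\
(1) {\em There are weightings $y_0\LL y_n$ with $|y_i|\le b_i$, and pairs $(y_i',S_i)$ satisfying \ref{cycles} for $y_i$ $(0\le i<n)$,
such that, with $y_{n+1}=0$,}
$$y_0=2y_1+2,\qquad y_i=2y_{i+1}+\frac{y_{i-1}^*}{16\ell}+y_{i-1}'\quad(1\le i\le n).$$
The sequences $(y_0\LL y_n)$ with $|y_i|\le b_i$ form a compact convex set. Assign to each of them the set of all sequences of right-hand sides,
over all valid choices of the pairs $(y_i',S_i)$. The $i$th right-hand side has total weight at most $b_i/2+b_i/2=b_i$. The assigned set is nonempty by
\ref{cycles}, and is convex because the conditions of \ref{cycles} are linear in $(y',S)$. The assignment has closed graph, because those
conditions are closed in $(y,y',S)$ and all variables lie in compact sets. By Kakutani's fixed point theorem~\cite{kakutani}, some sequence
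belongs to the set assigned to it. This proves (1).

\bigskip

For $v\in A$, let $h(v)$ be the largest $i$ with $y_i(F(v))\ge2$; thus $0\le h(v)<n$. Let $W=64\ell$. Since $y_j\ge2y_{j+1}$ for all $j$, every $u\in A$
satisfies
\begin{equation}
\sum_{h(u)\le i<n}y_i(F^+(u))\le16\ell\sum_{j>h(u)}y_j(F(u))\le W.\tag{$*$}
\end{equation}
Let $\beta=1/(2KW)$. Call a nonempty set $B$ {\em $i$-dense} if $y_i(B)\le W$ and $\sum_{x'\in B}S_i(x,x')y_i(x')\ge\beta$ for each $x\in B$.
Such a set has $y_i(B)\ge\beta$.
\\
\\
(2) {\em If $v\in A$ and $h(v)=i$, then $F(v)$ includes an $i$-dense set.}
\\
\\
We have $2\le y_i(F(v))\le W$ and $y_i'(F(v))\le y_{i+1}(F(v))<2$. So the second bullet of \ref{cycles} gives $(S_i)_{y_i}[F(v)]>1/K$.
Starting with $B=F(v)$, repeatedly delete a vertex $x$ that violates the condition above. Each deletion decreases $(S_i)_{y_i}[B]$ by at
most $2\beta y_i(x)$. The total decrease is at most $2\beta W=1/K$, so a nonempty set remains. This proves (2).

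\bigskip

Let $s=\lceil(K+1)/\beta\rceil$ and $\eta=s^{-2}\le\beta$. For $0\le i<n$, let $\mathcal B_i$ be a maximal family of $i$-dense sets whose
pairwise intersections have $y_i$-weight less than $\eta$. No vertex $x$ belongs to $s$ members of $\mathcal B_i$, for otherwise
$$K\ge\sum_{x'}S_i(x,x')y_i(x')\ge s\beta-\binom s2\eta>K.$$
For $B\in\mathcal B_i$, apply \ref{net} to the restriction of $y_i$ to $B$, with parameter $\eta/W$. This gives a set $R_i(B)$ of bounded size
that meets $N(v)$ whenever $y_i(B\cap N(v))\ge\eta$.

Let $v\in A$ and $i=h(v)$. By (2) and maximality, there exists $B_v\in\mathcal B_i$ with $y_i(B_v\cap F(v))\ge\eta$. Let $\mu_v$ be
proportional to $y_i$ on $B_v\cap F(v)$, and zero elsewhere, and let $f(v)$ be a neighbour of $v$ in $R_i(B_v)$. For $u\in A$, let $M(u)$ be
the union of the sets $R_i(B)$ over all $i,B$ with
$$h(u)\le i<n,\qquad B\in\mathcal B_i,\qquad y_i(B\cap F^+(u))>\vare\eta.$$
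By $(*)$ there are at most $sW/(\vare\eta)$ such pairs, so $M(u)$ has bounded size. If $h(u)\le h(v)=i$ and $f(v)\notin M(u)$, then
$y_i(B_v\cap F^+(u))\le\vare\eta$, and so $\mu_v(F^+(u))\le\vare$. This proves \ref{order}.~\bbox

\section{Covering the edges with lists}

In this section and the next we suppose that \ref{local} is false. Let $G$ be the disjoint union of a sequence of graphs in $\cC$ with unbounded
chromatic number, and let $V=V(G)$. Every finite induced subgraph of $G$ belongs to $\cC$. We shall often pass to smaller subgraphs, and it is
convenient to make all these choices in advance.

A {\em packing} is a set of pairwise disjoint nonempty finite subsets of $V$, called its {\em parts}. It is {\em large} if its parts induce
subgraphs of unbounded chromatic number. The packing $P\wedge Q$ consists of the nonempty intersections of a part of $P$ with a part of $Q$.
We write $P\le Q$ if every part of $P$ lies in a part of $Q$. By Zorn's lemma there is a maximal nonempty family $\cP$ of packings such that
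$P_1\wedge\cdots\wedge P_m$ is large for all $P_1\LL P_m\in\cP$. Thus $\cP$ is closed under $\wedge$, and it contains every packing $Q$ such that
$P\wedge Q$ is large for all $P\in\cP$.

A statement about vertices $u,v$ holds {\em eventually} if there exists $P\in\cP$ such that it holds whenever $u,v$ (possibly equal) lie in the same
part of $P$; we call $P$ a {\em witness}. A function $g$ on $V$ is {\em flat} if eventually $g(u)=g(v)$, and {\em proper} if eventually
$g(u)\ne g(v)$ for adjacent $u,v$. No function is both. Let $\cU$ be the family of subsets of $V$ that include all the parts of some member of $\cP$.
A property of $v$ holds {\em almost everywhere} if it holds on a member of $\cU$. For $g,g':V\to V$, write $g\approx g'$ unless eventually
$g(u)\ne g'(v)$.

\begin{thm}\label{filter}
The family $\cU$ is an ultrafilter, and every function on $V$ is flat or proper. The relation $\approx$ is an equivalence relation, and every function
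equivalent to a proper function is proper.
\end{thm}
\Proof
Clearly $\cU$ is a filter. Write $P|X$ for the restriction of a packing $P$ to $X\subseteq V$. If neither $X$ nor $V\setminus X$ is in $\cU$, then
by maximality there exists $P\in\cP$ such that neither $P|X$ nor $P|(V\setminus X)$ is large. This is impossible, so $\cU$ is an ultrafilter.

Let $P^g$ be obtained by splitting the parts of $P$ according to the values of $g$. If $g$ is not flat, then by maximality $P^g$ is not large for some
$P\in\cP$. So some function $c$ with finite range is a proper vertex-colouring of every part of $P^g$. Splitting parts into boundedly many pieces
preserves largeness, so $P^c\in\cP$; and $P^c$ witnesses that $g$ is proper.

Suppose that $g\approx g'$ and $P\in\cP$. Then for almost every $v$, the part of $P$ containing $v$ has a vertex $u$ with $g(u)=g'(v)$. Otherwise,
restricting $P$ to the remaining vertices would show that eventually $g(u)\ne g'(v)$. If also $g'\approx g''$, we can choose one $v$ that works for both
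$g$ and $g''$, and so $g\approx g''$. Reflexivity and symmetry are clear. The same observation shows that if $g$ is flat, then $g'=g$ almost
everywhere, and so $g'$ is flat. This proves \ref{filter}.~\bbox

For $P\in\cP$, a {\em $P$-selector} is a function $f:V\to V$ such that, almost everywhere, $f(v)$ is a neighbour of $v$ in the same part of $P$.
Such functions exist, because every member of $\cP$ has a part containing an edge. A selector is not flat, because neighbourhoods have bounded chromatic
number, and so it is proper.

A finite set $\Lambda$ of functions from $V$ to $V$ defines lists $\Lambda(v)=\{g(v):g\in\Lambda\}$. We call $\Lambda$ a {\em cover} if its members are
proper, and eventually $\Lambda(u)\cap\Lambda(v)\ne\emptyset$ for adjacent $u,v$. The previous sections combine to give:

\begin{thm}\label{cover}
For every $P_0\in\cP$ there is a cover, each member of which is equivalent to a $P_0$-selector.
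\end{thm}
\Proof
Call a set of functions {\em admissible} if it is finite and each member is equivalent to a $P_0$-selector. Suppose that no admissible set is a cover.
\\
\\
(1) {\em Let $\Lambda$ be admissible, and let $M$ be a list assignment of bounded size whose lists are subsets of $V$. Then there is an admissible
$\Lambda'\supseteq\Lambda$ such that, eventually, $\Lambda'(u)\cap\Lambda'(v)=\emptyset$ implies $\Lambda(u)\cap M(v)=\emptyset$.}
\\
\\
Choose functions $g_1\LL g_m$ with $M(v)\subseteq\{g_1(v)\LL g_m(v)\}$ for all $v$. Add to $\Lambda$ those $g_j$ that are equivalent to a member of
$\Lambda$. Each of the others eventually satisfies $g_j(v)\notin\Lambda(u)$. This proves (1).

\bigskip

We build a tower in which $G_i$ is the disjoint union of the subgraphs induced on the parts of some $P_i\in\cP$, and $L_i$ is given by an admissible set
$\Lambda_i$. Start with $P_0$, and let $\Lambda_0$ consist of one $P_0$-selector.

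Suppose we have reached height $i<n_0$. Apply \ref{extend} in each part of $P_i$, with $L=L_i$, to obtain $Y,Z$ of bounded size, and hence sets $F(v)$.
Let $A=\{v\in V(G_i):F(v)\ne\emptyset\}$. (Where they are undefined, lists are taken to be empty and functions are extended arbitrarily.)
Apply (1) to $\Lambda_i$ and $Z$. The resulting set is not a cover, so every member of $\cP$ has a part containing vertices $v,x$ with
$x\in F(v)$. Thus $A$ meets every member of $\cU$, and so $A\in\cU$.

Apply \ref{order} in each part of $P_i$, with $\vare=1/(2qr)$, to obtain $h,f,M$ and the distributions $\mu_v$. Then $f$ is a $P_0$-selector. For $v\in A$ let
$$M'(v)=\bigl\{a\in V:\mu_v(\{x:a\in Z(Y(x))\})>\vare/|\Lambda_i|\bigr\}.$$
These sets have bounded size, since the sets $Z(Y(x))$ do. There is a colour $c_{i+1}$ such that, for almost every $v$, if $x$ is drawn from $\mu_v$ then
$xv$ has colour $c_{i+1}$ with probability at least $1/q$. Apply (1) to $\Lambda_i\cup\{f\}$ and the lists $M(v)\cup M'(v)$, obtaining $\Lambda_{i+1}$.
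Choose a witness $P_{i+1}\le P_i$ whose parts contain only vertices of $A$ with the colour property just stated. Let $h_{i+1}=h$.

Let $\tau$ be an $L_{i+1}$-rainbow $h_{i+1}$-topped shoot of $G_{i+1}$, with root $v$. Every other vertex $u$ of $\tau$ satisfies
$$h(u)\le h(v),\qquad f(v)\notin M(u),\qquad L_i(u)\cap M'(v)=\emptyset.$$
Draw $x$ from $\mu_v$. For each such $u$, each of the two displayed conditions of \ref{extend} fails with probability at most $\vare$. Since
$2(r-1)\vare<1/q$, some $x\in F(v)$ satisfies all these conditions and is joined to $v$ by an edge of colour $c_{i+1}$. By \ref{extend}, the tower now has
height $i+1$. Hence we can reach height $n_0$, contrary to \ref{tower}. This proves \ref{cover}.~\bbox

\section{Finding the tree from the covers}

The example to keep in mind is the shift graph of Erd\H{o}s and Hajnal~\cite{eh}, in which $(a,b)$ is adjacent to $(b,c)$ for integers $a<b<c$.
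The ends of every edge share a coordinate, and an induced tree is obtained by always choosing a new value for the other one. We imitate this using
selectors that retain as little information as possible. The comparison we use is a variant of the Rudin--Keisler order on ultrafilters
(see~\cite{cn}). Shift graphs also play a central part in the work of Halevi, Kaplan and Shelah~\cite{hks} on graphs that are stable in the
model-theoretic sense, which helped to suggest this approach.

A {\em local map} is a family $\sigma=(\sigma_v:v\in V)$ of maps from $V$ to $V$ such that $v\mapsto\sigma_v$ is flat. Every map from $V$ to $V$ may be
regarded as a local map, and local maps can be composed. For $g:V\to V$, define $\sigma g(v)=\sigma_v(g(v))$. If $g\approx g'$ then
$\sigma g\approx\sigma g'$. Write $g\preceq f$ if $g\approx\sigma f$ for some local map $\sigma$. This relation is reflexive and transitive, and depends only on
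equivalence classes.

\begin{thm}\label{fixed}
If $\sigma$ is a local map and $\sigma g\approx g$, then $\sigma g=g$ almost everywhere.
\end{thm}
\Proof
By a lemma of Kat\v{e}tov~\cite{katetov}, for every map $\pi:V\to V$ there is a 3-colouring of $V$ in which $a$ and $\pi(a)$ get different colours whenever
$a\ne\pi(a)$. Fix one for each map, and let $c_v$ be the one for $\sigma_v$. Each of $c_v(g(v))$ and $c_v(\sigma g(v))$ is constant almost everywhere.
Since $\sigma g\approx g$, and eventually $c_u=c_v$, the two constants are equal. This proves \ref{fixed}.~\bbox

\begin{thm}\label{choose}
We can choose a $P$-selector $f_P$ for each $P\in\cP$ so that one of the following holds:
\begin{itemize}
\item for each $P\in\cP$ there is a cover with no member $g\preceq f_P$; or
\item there are a cover $\Lambda$ and a function $\rho$, such that $f_P\preceq\rho$ for all $P\in\cP$, and every $g\in\Lambda$ with $g\preceq\rho$
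satisfies $g\approx\rho$.
\end{itemize}
\end{thm}
\Proof
If the first outcome cannot be achieved, then there exists $P_0\in\cP$ such that, for every $P_0$-selector $f$, every cover has a member $g\preceq f$.
Let $\Lambda$ be the cover given by \ref{cover} for $P_0$, and let $\rho\in\Lambda$ be minimal under $\preceq$. For each $P\in\cP$, the cover given
by \ref{cover} for $P$ has a member $g\preceq\rho$, and so there is a $P$-selector $f_P\preceq\rho$.

If $g\in\Lambda$ and $g\preceq\rho$, then $\rho\preceq g$ by minimality, so $\sigma g\approx\rho$ for some local map $\sigma$. Replace each such $g$ by
$\sigma g$, using the same $\sigma$ for equivalent members of $\Lambda$. The new functions are proper, by \ref{filter}. Eventually, an equality
$g(u)=g'(v)$ with $g,g'\in\Lambda$ can only occur when $g\approx g'$, and is then preserved by the replacement. So we still have a cover, and the
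second outcome holds. This proves \ref{choose}.~\bbox

Fix these selectors. We use them to define a typical walk. Let $\cV$ be an ultrafilter on the set $\cP$ that contains $\{P\in\cP:P\le Q\}$ for every
$Q\in\cP$; ``almost all $P$'' refers to $\cV$. Define ultrafilters $\cW_m$ on $V^{m+1}$ as follows. Let $\cW_0=\cU$. For $A\subseteq V^{m+2}$ let
$$A^P=\{(v_0\LL v_m):(f_P(v_0),v_0\LL v_m)\in A\},$$
and put $A\in\cW_{m+1}$ if $A^P\in\cW_m$ for almost all $P$.

Deleting the first coordinate sends $\cW_{m+1}$ to $\cW_m$, directly from the definition. So does deleting the last. For $m=0$, this is because
if $X\in\cU$, then for almost all $P$ the parts of $P$ lie in $X$, and hence $f_P(v)\in X$ almost everywhere. The general case follows by induction on $m$.

Consequently we may say that a statement about finitely many of $v_0,v_1,\ldots$ holds {\em almost surely} if it defines a member of $\cW_m$, for any
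large enough $m$. Either a statement or its negation holds almost surely, and this is unaffected by adding one to every subscript. For each $Q\in\cP$,
almost surely $v_0,v_1$ are adjacent and lie in the same part of $Q$. Hence almost surely $v_0\LL v_m$ is a walk within one part of $Q$. In particular,
if $g(v_i)=g'(v_j)$ almost surely, then $g\approx g'$.

\begin{thm}\label{fresh}
For almost all $P$ there is a cover $\Lambda$ such that, for every $g\in\Lambda$, every local map $\sigma$ and every $m\ge1$, almost surely
$\sigma f_P(v_0)\ne g(v_m)$.
\end{thm}
\Proof
This is immediate in the first outcome of \ref{choose}, so let $\Lambda,\rho$ be as in the second. If $P$ witnesses that $\Lambda$ is a cover, then
$\Lambda(f_P(v))$ meets $\Lambda(v)$ almost everywhere. Since $\Lambda$ is finite, there exist $a,b\in\Lambda$ such that for almost all $P$ we have
$af_P=b$ almost everywhere. Call $P$ {\em good} if this holds and $P$ witnesses that $b$ is proper. Almost all $P$ are good.
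\\
\\
(1) {\em If $P$ is good, $\sigma$ is a local map, and $\sigma f_P\approx g\in\Lambda$, then $\sigma f_P=b$ almost everywhere.}
\\
\\
We have $b,g\preceq f_P\preceq\rho$, and so $b\approx\rho\approx g$. Choose a local map $\pi$ with $\pi\rho\approx f_P$. Then
$\pi af_P\approx\pi b\approx f_P$, and \ref{fixed} gives $\pi b=f_P$ almost everywhere. Hence $\sigma\pi b\approx\sigma f_P\approx b$. By \ref{fixed}
again, $\sigma f_P=\sigma\pi b=b$ almost everywhere. This proves (1).

\bigskip

Suppose that $P$ is good, and that $\sigma f_P(v_0)=g(v_m)$ almost surely, where $g\in\Lambda$ and $m\ge1$. By (1), $b(v_0)=g(v_m)$ almost surely.
By the definition of $\cW_m$, there is a good $Q$ such that $b(f_Q(v_0))=g(v_{m-1})$ almost surely. Thus $bf_Q\approx g$, and (1) gives
$b(f_Q(v))=b(v)$ almost everywhere. This is impossible, since $Q$ witnesses that $b$ is proper. This proves \ref{fresh}.~\bbox

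Let $B_m$ be the rooted tree in which all leaves have depth $m$ and every other node has $t$ children. Two nodes are {\em incomparable} if neither is an
ancestor of the other. For $A\subseteq V^{m+1}$, a {\em fan in $A$} is a map from $V(B_m)$ to $V$ that sends every root-to-leaf path to a member of $A$,
and sends incomparable nodes to nonadjacent (possibly equal) vertices.

\begin{thm}\label{fan}
For every $m\ge0$ and every $A\in\cW_m$ there is a fan in $A$.
\end{thm}
\Proof
This is trivial for $m=0$. Assume it for $m$, and suppose that there is no fan in $A\in\cW_{m+1}$. Choose $P$ with $A^P\in\cW_m$ and with a cover
$\Lambda$ as in \ref{fresh}, and let $Q$ witness that $\Lambda$ is a cover. By the {\em list} of a node of a fan we mean the $\Lambda$-list of its image.

For a part $C$ of $Q$ and a vertex $x$, let $\mathcal F(C,x)$ be the set of fans in $A^P$, with image in $C$, that send the root to a neighbour $v$ of $x$
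with $f_P(v)=x$. Let $s=t\kappa(|\Lambda|+1)$. Choose a sequence of at most $s$ members of $\mathcal F(C,x)$, as long as possible and with repetition allowed,
such that the non-root lists of each fan are disjoint from all the lists of the earlier fans.
\\
\\
(1) {\em This sequence has fewer than $s$ terms.}
\\
\\
Suppose not. Non-root lists from different terms are disjoint, so the root list of each term meets non-root lists of at most $|\Lambda|$ earlier terms.
By greedy colouring, there are $t\kappa$ terms among which no root list meets a non-root list of another term. The images of their roots lie in $N(x)$, so
for some $t$ of them these images are pairwise nonadjacent. Adjacent vertices of $C$ have intersecting lists, and so nodes from two different ones of these
$t$ fans have nonadjacent images. Adding a new root, mapped to $x$, gives a fan in $A$, a contradiction. This proves (1).

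\bigskip

Let $Z(C,x)$ be the union of all the lists in the sequence. Its size is bounded independently of $C$ and $x$. By (1), every member of $\mathcal F(C,x)$ has a
non-root list that meets $Z(C,x)$. There is a finite set $\Sigma$ of local maps, each constant on the parts of $Q$, such that
$Z(C,x)\subseteq\{\sigma_v(x):\sigma\in\Sigma\}$ for all $C,x$ and all $v\in C$.

Let $A'$ be the set of $(v_0\LL v_m)\in A^P$ such that $v_0\LL v_m$ lie in one part of $Q$, the vertex $v_0$ is adjacent to $f_P(v_0)$, and
$$\sigma f_P(v_0)\ne g(v_j)\qquad\text{for all }\sigma\in\Sigma,\ g\in\Lambda\text{ and }1\le j\le m.$$
By \ref{fresh}, $A'\in\cW_m$, so there is a fan in $A'$. It belongs to some $\mathcal F(C,x)$, and none of its non-root lists meets $Z(C,x)$, a contradiction.
This proves \ref{fan}.~\bbox

It remains to remove the edges along the branches of a fan, and to control the colours. This completes the proof of \ref{local}, which we restate:

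\begin{thm}\label{localagain}
The graphs in $\cC$ have bounded chromatic number.
\end{thm}
\Proof
Suppose not, and use the notation above. Let $D$ be the set of $d\ge1$ such that $v_0,v_d$ are almost surely adjacent; thus $1\in D$.
\\
\\
(1) {\em $D$ is finite.}
\\
\\
Fix a linear order of $V$ and a cover $\Lambda$. Each $g\in\Lambda$ is proper, so either $g(v_0)<g(v_1)$ almost surely or $g(v_0)>g(v_1)$ almost surely.
Hence for every $m$, almost surely $g(v_0)\LL g(v_m)$ is strictly monotone. For each $d\in D$ there exist $g',g\in\Lambda$ with $g'(v_0)=g(v_d)$ almost surely.
By monotonicity, no pair $(g',g)$ serves two values of $d$, and so $|D|\le|\Lambda|^2$. This proves (1).

\bigskip

Let $d=\max D$, and let $c$ be the colour that $v_0v_d$ has almost surely. Let $A$ be the set of sequences $(v_0\LL v_{dt})$ in which $v_iv_j$ is an edge of
colour $c$ whenever $j-i=d$, and is not an edge whenever $j-i>d$. Then $A\in\cW_{dt}$, so by \ref{fan} there is a fan in $A$.

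Root $T$, and send its vertices of depth $i$ to nodes of $B_{dt}$ of depth $di$, in such a way that the children of each vertex go to distinct descendants of
its image. Compose this map with the fan. Edges of $T$ go to edges of colour $c$. Two nonadjacent vertices of $T$ correspond either to incomparable nodes, or to
nodes at distance at least $2d$ on one root-to-leaf path, and in both cases their images are nonadjacent. So $G$ has a monochromatic induced copy of $T$, a
contradiction. This proves \ref{localagain}, and hence \ref{main}.~\bbox

\section{Limits to further extension}

Two natural strengthenings of \ref{main} are false, even for the four-vertex path. In both examples the chromatic number tends to infinity with $n$, by
Ramsey's theorem.

First, the tree cannot always be found in a given colour class of large chromatic number. Take the increasing triples from $\{1\LL n\}$ as vertices. Join
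$(a,b,c)$ to $(b,c,d)$ in red, and to $(c,d,e)$ in blue. Each colour class is triangle-free, so the clique number is at most five, and the red class has large
chromatic number. Direct each red edge towards the triple with larger first entry. The ends of a directed red path with two edges are joined in blue. So an
induced red four-vertex path would have the form $u\to v\leftarrow w\to z$; but then $uz$ is a red edge.

Second, it is not enough to bound the number of colours at each vertex. In the shift graph on the increasing pairs from $\{1\LL n\}$, give colour $b$ to the
edge between $(a,b)$ and $(b,c)$. This graph is triangle-free and each vertex sees at most two colours. Every colour class is complete bipartite, so there is no
monochromatic induced four-vertex path.

Finally, the proof of \ref{linear} is finitary, but sections 5 and 6 use ultrafilters, and our proof gives no explicit value for the constant $c$ in \ref{main}.
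It would be interesting to know how this constant grows with the number of colours.

\end{document}
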